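# The double cap problem and analytic continuation of kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Witsenhausen's problem asks for the largest measure of a subset of the sphere $S^{n-1}$ that contains no two orthogonal vectors. Kalai conjectured that two opposite caps of radius $\pi/4$ are optimal. We prove that the double cap is optimal up to a factor $2+o(1)$ as $n\to\infty$. This determines the order of magnitude of the answer, whose exponential rate was previously unknown. The exact conjecture remains open.

The proof places the averaging operator over orthogonal pairs in a holomorphic family of kernels with explicit eigenvalues, and continues the family beyond the range in which the kernels are integrable.

We obtain two further results. A measurable subset of $\mathbb R^n$ avoiding the distance 1 has density at most $Cn^82^{-n}$. A measurable product-free subset of $SU(N)$ has exponentially small measure, as Gowers conjectured.

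**Contents**

Introduction
1. The kernels $T^s$
2. Analytic continuation and zeros
3. Boundary values
4. Sets avoiding the unit distance
5. Product-free subsets of $SU(N)$
6. Conclusion: what remains of the problem

References

## Introduction

### (a) Preface

Many extremal problems on a homogeneous space forbid one relation between points and ask how large a measurable set can then be. Harmonic analysis offers a standard approach: average over the forbidden relation and diagonalize the resulting operator. In high dimension this gives weak bounds, and the best estimates have relied on finite configurations instead.

The standard approach uses a single kernel, which is a measure carried by the forbidden relation. But a compact set that avoids the relation also avoids a neighborhood of it. Hence derivatives of that measure can be used as well. In dimension $n$, derivatives of order up to about $n/2$ still define bounded operators. The purpose of this paper is to use all of them at once.

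### (b) The double cap problem

Let $W_n$ be the supremum of the normalized measures of measurable subsets of $S^{n-1}$ without orthogonal pairs. Witsenhausen [Wi] posed the problem of finding $W_n$ and proved that $W_n\le1/n$. Two opposite open caps of radius $\pi/4$ give
$$W_n\ge D_n,\qquad D_n\sim\frac{4}{\sqrt{2\pi n}}\,2^{-n/2},$$
and Kalai's double cap conjecture [Ka] asserts that $W_n=D_n$.

Frankl and Wilson [FW] proved an upper bound of about $1.13^{-n}$. Raigorodskii [Ra] improved it to about $1.225^{-n}$, which is the best asymptotic bound known to us. For small dimensions see [DP], [DOV].

Our main result (Theorem 3.1) gives
$$D_n\le W_n\le(2+o(1))\,D_n .$$
In particular, $W_n^{1/n}\to1/\sqrt2$. The theorem also covers pairs of sets, and the complex version of the problem, which arises in the classical simulation of quantum channels [Mo].

### (c) Unit distances

Let $m_1(\mathbb R^n)$ be the supremum of the upper densities of measurable sets with no two points at distance 1. Larman and Rogers [LR] showed that $m_1(\mathbb R^n)\ge(3+o(1))^{-n}$. A conjecture of Moser, Larman and Rogers on subsets of a ball suggested the upper bound $2^{-n}$. In the plane this bound was proved in [ACMVZ]. For large $n$, the best upper bound known to us is about $1.268^{-n}$, due to Bachoc, Passuello and Thiery [BPT].

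We prove (Theorem 4.1) that
$$m_1(\mathbb R^n)\le Cn^8\,2^{-n}.$$
Thus the measurable chromatic number of $\mathbb R^n$ is at least $(2-o(1))^n$.

### (d) Product-free sets

A subset of a group is product-free if it contains no solution of $xy=z$. Gowers [Go] bounded the measure of such a subset of $SU(N)$ by $O(N^{-1/3})$ and conjectured an exponential bound. Ellis, Kindler, Lifshitz and Minzer [EKLM] obtained $\exp(-cN^{1/3})$. They deduced this from a mixing theorem, for which the exponent $1/3$ is sharp. We prove the bound $C\exp(-cN)$ (Theorem 5.1), which is optimal up to the constants.

### (e) Kernels depending on a parameter

The method is taken from Olshanski's work on $U(\infty)$ [Ol]. There the functions $\det((1+U)^z(1+U^{-1})^w)$ on $U(N)$ are expanded in characters, and the coefficients turn out to be products of gamma functions [Ol, §6]. The formulas are then continued to values of the parameters that the original construction does not reach [Ol, §7].

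We treat the kernel $|\langle x,y\rangle|^{2s}$ in the same way. Its normalized eigenvalues are bounded by 1 in a half-plane that extends far beyond the range of integrability. At $s=0$ the kernel records the measure of a set. At the poles of the normalizing constant it degenerates to distributions carried by the orthogonal pairs.

A set without orthogonal pairs therefore produces a bounded holomorphic function with many prescribed zeros, and such a function must be small at $s=0$. Section 4 uses a Euclidean family of the same kind. Section 5 needs only the underlying principle described in (a).

### (f) Relation to other methods

Using only the first of our zeros corresponds to the linear programming bounds of [BNOV] and [OV]. For the sphere these recover Witsenhausen's $1/n$.

Several of our tools are classical:

- The family $|\langle x,y\rangle|^{2s}$ is the cosine transform of convex geometry [Ko].
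- The family in §4 is the one Stein used for spherical means [St1]. The high-order smoothness of such means also underlies [MS].
- Division by a Blaschke product is the usual device in the proof of Müntz's theorem.
- The use of an auxiliary function with nonnegative Fourier transform in §4 follows Delsarte's method, as in [CE].

Throughout, $c$ and $C$ denote positive absolute constants unless stated otherwise.

## 1. The kernels $T^s$

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and let $n\ge2$. Denote by $X$ the space of lines in $\mathbb F^n$ and by $\sigma$ its invariant probability measure. Set
$$b=\tfrac12\dim_{\mathbb R}\mathbb F,\qquad a=bn.$$
For lines $x,y$ represented by unit vectors, let $T(x,y)=|\langle x,y\rangle|^2$.

For fixed $x$ and random $y$, the variable $T$ has the beta distribution on $[0,1]$, with density proportional to $t^{b-1}(1-t)^{a-b-1}$. Write $\mathbb E$ for the corresponding expectation. Then
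$$Z(s):=\mathbb E\,T^s=\frac{\Gamma(a)\,\Gamma(s+b)}{\Gamma(b)\,\Gamma(s+a)} .\tag{1.1}$$

Let $R_k$ be the orthogonal polynomial of degree $k$ for this distribution, normalized by $R_k(1)=1$. We use the Funk–Hecke theorem in the following form (see, e.g., [He]). There is an orthogonal decomposition $L^2(X,\sigma)=\bigoplus_{k\ge0}H_k$, where $H_0$ consists of the constants. For continuous $\kappa$, the integral operator with kernel $\kappa(T(x,y))$ acts on $H_k$ as the scalar $\mathbb E[\kappa(T)R_k(T)]$.

**Lemma 1.1.** *For $s\ge0$ we have $\mathbb E[T^sR_k(T)]=Z(s)\,m_k(s)$, where*
$$m_k(s)=\prod_{j=0}^{k-1}\frac{s-j}{s+a+j}.\tag{1.2}$$

*Proof.* In Pochhammer notation, $Z(s+i)/Z(s)=(s+b)_i/(s+a)_i$. Hence $\mathbb E[T^sR_k]/Z(s)$ is a polynomial in $s$ of degree at most $k$, divided by $(s+a)_k$. By orthogonality it vanishes at $s=0,\dots,k-1$. As $s\to\infty$ it tends to $R_k(1)=1$. These properties determine it. ∎

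**Remark 1.2.** For $\mathbb F=\mathbb R$ and $n=2$, the space $X$ is a circle and $T^s$ is proportional to $|1+u|^{2s}$. Formula (1.2) then becomes [Ol, Lemma 6.6] with $z=w=s$, after normalization.

The substitution
$$\zeta=-\frac{s}{s+a}\tag{1.3}$$
maps the half-plane $\operatorname{Re}s>-a/2$ onto the unit disk and sends $s=0$ to $\zeta=0$. We use the same letter for a function of $s$ and for the corresponding function of $\zeta$. For $-1<r<1$, set
$$\ell_r(\zeta)=\frac{r-\zeta}{1-r\zeta}.$$

**Lemma 1.3.** *The function $m_k$ is a finite Blaschke product:*
$$m_k=\prod_{j=0}^{k-1}\ell_{-j/(a+j)}(\zeta).$$
*In particular, $|m_k|\le1$ in the closed disk and $|m_k|=1$ on its boundary.*

*Proof.* Substitute $s=-a\zeta/(1+\zeta)$ into each factor of (1.2). ∎

## 2. Analytic continuation and zeros

In this section we obtain the correct exponential rate. The remaining factor of order $\sqrt n$ is removed in §3.

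**Definition 2.1.** A pair $(A,B)$ of measurable subsets of $X$ is *avoiding* if $T(x,y)\ne0$ for all $x\in A$ and $y\in B$.

For example, let $A=\{x: T(x,x_0)>\frac12\}$. Then $(A,A)$ is avoiding, by Bessel's inequality. We denote the measure of this set by $D_n$. In the real case it is the double cap.

By inner regularity, it suffices to prove upper bounds for compact avoiding pairs. A compact subset of the sphere without orthogonal pairs projects to a compact set $A\subset X$ of at least the same measure, and $(A,A)$ is avoiding. So our bounds apply to $W_n$.

Fix a compact avoiding pair $(A,B)$. Let $c_k$ be the inner product of the projections of $1_A$ and $1_B$ to $H_k$. Then
$$c_0=\sigma(A)\sigma(B),\qquad \sum_k|c_k|\le\sqrt{\sigma(A)\sigma(B)}.\tag{2.1}$$
Define
$$M=\sum_{k\ge0}c_k\,m_k .$$

**Proposition 2.2.** *The function $M$ is holomorphic in the disk $|\zeta|<1$ and continuous on its closure. Moreover:*

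(i) *$|M|\le\sqrt{\sigma(A)\sigma(B)}$;*

(ii) *$M(0)=\sigma(A)\sigma(B)$;*

(iii) *$M$ vanishes at $s=-b-j$ for every integer $j\ge0$ with $b+j<a/2$.*

*Proof.* By Lemma 1.3 and (2.1), the series converges uniformly on the closed disk and satisfies (i). Claim (ii) holds because $m_k(0)=0$ for $k\ge1$.

For (iii), consider
$$J(s)=\int_A\int_B T(x,y)^s\,\sigma(dy)\,\sigma(dx).$$
The function $T$ is bounded away from zero on the compact set $A\times B$, so $J$ is entire. By Lemma 1.1,
$$M(s)=J(s)/Z(s)\qquad\text{for } s\ge0.$$
By (1.1), the function $1/Z$ is holomorphic for $\operatorname{Re}s>-a$. Hence the identity persists in the half-plane $\operatorname{Re}s>-a/2$. Finally, $1/Z$ vanishes at the indicated points. ∎

**Theorem 2.3.** *For every avoiding pair,*
$$\sqrt{\sigma(A)\sigma(B)}\le\Pi_n:=\prod_{j\ge0:\ b+j<a/2}\frac{b+j}{a-b-j}.$$
*In particular,*
$$W_n\le\prod_{\substack{1\le l<n/2\\ l\ \mathrm{odd}}}\frac{l}{n-l}.$$

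*Proof.* Under (1.3), the zeros in Proposition 2.2 become the points
$$r_j=\frac{b+j}{a-b-j}\in(0,1).$$
Put
$$Q(\zeta)=\prod_{j\ge0:\ b+j<a/2}\ell_{r_j}(\zeta),\tag{2.2}$$
so that $Q(0)=\Pi_n$. The quotient $M/Q$ is holomorphic in the disk and continuous on its closure, and $|Q|=1$ on the circle. The maximum principle gives $\sigma(A)\sigma(B)/\Pi_n\le\sqrt{\sigma(A)\sigma(B)}$. ∎

**Lemma 2.4.** *As $n\to\infty$,*
$$D_n\sim\frac{2a^{b-1}2^{-a}}{\Gamma(b)},\qquad \Pi_n\sim\sqrt{\frac{\pi a}{2}}\;D_n .$$

*Proof.* The first relation follows from
$$D_n=\frac{\Gamma(a)}{\Gamma(b)\Gamma(a-b)}\int_{1/2}^1t^{b-1}(1-t)^{a-b-1}dt,$$
since the integral concentrates at $t=1/2$.

Let $p$ be the number of factors in $\Pi_n$. Then
$$\Pi_n=\frac{\Gamma(b+p)\,\Gamma(a+1-b-p)}{\Gamma(b)\,\Gamma(a+1-b)}.$$
The two arguments in the numerator add up to $a+1$ and differ by $O(1)$. So the numerator is asymptotic to $\Gamma(\frac{a+1}2)^2$. The duplication formula now gives $\Pi_n\sim\sqrt{2\pi}\,a^{b-1/2}2^{-a}/\Gamma(b)$. ∎

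## 3. Boundary values

Our aim here is the following result.

**Theorem 3.1.** *In both the real and the complex case, every avoiding pair satisfies*
$$\sqrt{\sigma(A)\sigma(B)}\le(2+o(1))\,D_n,$$
*where $o(1)$ depends only on $n$ and tends to zero as $n\to\infty$.*

The maximum principle ignores the oscillation of $m_k/Q$ on the circle. The next two lemmas take it into account. Write
$$\frac{m_k}{Q}(e^{i\omega})=e^{i\Psi_k(\omega)}$$
with $\Psi_k$ real and smooth. For $0<\omega<\pi$, put $u=\tan(\omega/2)$.

**Lemma 3.2.**

(i) *For $a\ge8$ and all $k$, we have $\Psi_k''(\omega)\ge c\,a\sin\omega$ on $(0,\pi)$.*

(ii) *Suppose that $n\to\infty$ and $1+2k/a\to L<\infty$. Then $a^{-1}\Psi_k'$ converges, with all derivatives and uniformly on compact subsets of $(0,\pi)$, to*
$$g_L(\omega)=\frac{1+u^2}{4}\,\log\frac{u^2(L^2+u^2)}{(1+u^2)^2}.$$
*At a zero of $g_L$ we have $g_L'(\omega)=1/(4u)$.*

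(iii) *If $n\to\infty$ and $k/a\to\infty$, then $a^{-1}\Psi_k'\to+\infty$ uniformly on compact subsets of $(0,\pi)$.*

*Proof.* The derivative of $\arg\ell_r(e^{i\omega})$ is the Poisson kernel
$$P_r(\omega)=\frac{1-r^2}{1-2r\cos\omega+r^2}=\frac{\gamma(1+u^2)}{\gamma^2+u^2},\qquad\gamma=\frac{1-r}{1+r}.$$
Thus
$$\Psi_k'=\sum_{j=0}^{k-1}P_{-j/(a+j)}\ -\sum_{j\ge0:\ b+j<a/2}P_{r_j}.\tag{3.1}$$

(i) We have
$$P_r'(\omega)=-\frac{2r(1-r^2)\sin\omega}{(1-2r\cos\omega+r^2)^2}.$$
Hence every term of (3.1), taken with its sign, is nondecreasing on $(0,\pi)$. At least $a/4-1$ indices $j$ satisfy $a/8\le b+j\le3a/8$. For these, $r_j\in[\frac17,\frac35]$, and so $-P'_{r_j}\ge c\sin\omega$.

(ii) The values of $\gamma$ are $1+2j/a$ in the first sum and $1-2(b+j)/a$ in the second. Therefore, after multiplication by $2/a$, the two sums are Riemann sums for the integrals of $\gamma(1+u^2)/(\gamma^2+u^2)$ over $[1,L]$ and $[0,1]$, respectively. The same is true of their derivatives. This proves the convergence.

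At a zero of $g_L$ we have $L^2+u^2=(1+u^2)^2/u^2$. The $u$-derivative of the logarithm is then
$$\frac2u+\frac{2u^3}{(1+u^2)^2}-\frac{4u}{1+u^2}=\frac{2}{u(1+u^2)^2}.$$
Since $du/d\omega=(1+u^2)/2$, we get $g_L'=1/(4u)$.

(iii) By (3.1), $\Psi_k'$ increases with $k$. Now apply (ii) with arbitrarily large $L$. ∎

The last formula in (ii) suggests a weight of modulus $u^{-1/2}$. We use a smooth approximation to it. Fix $0<\varrho<1$ and set
$$h(\zeta)=\frac{(1-\zeta)(1+\zeta)^2}{(1-\varrho^2\zeta^2)^{3/2}}.$$
This function is holomorphic near the closed disk, with $h(0)=1$ and $h(\pm1)=0$. On the circle, $|1-\varrho^2\zeta^2|\ge\varrho\,|1-\zeta^2|$. Hence
$$|h(e^{i\omega})|\le\varrho^{-3/2}u^{-1/2},\qquad0<\omega<\pi.\tag{3.2}$$
Define
$$I_k=\frac1{2\pi}\int_{-\pi}^{\pi}h(e^{i\omega})\,e^{i\Psi_k(\omega)}\,d\omega .$$

**Lemma 3.3.** *We have*
$$\limsup_{n\to\infty}\ \sqrt a\,\sup_{k\ge0}|I_k|\le\varrho^{-3/2}\sqrt{8/\pi}.$$

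*Proof.* The integrand takes conjugate values at $\pm\omega$. So $|I_k|$ is at most $1/\pi$ times the modulus of the integral over $(0,\pi)$.

Fix a small $\eta>0$. Choose a smooth function $0\le\chi\le1$ that equals 1 on $[\eta,\pi-\eta]$, is supported in $[\eta/2,\pi-\eta/2]$, and satisfies $|\chi'|\le C/\eta$. In this proof the constants may depend on $\varrho$.

*Step 1: the endpoints.* We use van der Corput's lemma [St2, Chapter VIII, §1.2]: if $\Psi''\ge\lambda>0$ on an interval, then on that interval
$$\Big|\int fe^{i\Psi}\Big|\le C\lambda^{-1/2}\Big(\sup|f|+\int|f'|\Big).$$
Apply it to $f=(1-\chi)h$ on $[\tau/2,\tau]$, where $\tau=\eta,\eta/2,\eta/4,\dots$. The expression in parentheses is $O(\tau)$, and Lemma 3.2(i) allows $\lambda=ca\tau$. So this interval contributes $O(\sqrt{\tau/a})$.

The endpoint $\pi$ is treated in the same way. Summing, we obtain, uniformly in $k$,
$$\Big|\int_0^\pi(1-\chi)\,h\,e^{i\Psi_k}\,d\omega\Big|\le C\sqrt{\eta/a}.$$

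*Step 2: the interior.* We claim that for every sequence $k=k(n)$,
$$\limsup_{n\to\infty}\sqrt a\,\Big|\int_0^\pi\chi\,h\,e^{i\Psi_k}\,d\omega\Big|\le\varrho^{-3/2}\sqrt{8\pi}.\tag{3.3}$$
Passing to a subsequence, we may assume that $1+2k/a\to L\in[1,\infty]$.

Suppose first that $L=\infty$, or that $g_L$ has no zero on the support of $\chi$. Then $|\Psi_k'|/a$ is eventually bounded away from zero on that support. Since $\Psi_k'$ is monotone, integration by parts shows that the integral is $O(1/a)$.

In the remaining case, $g_L$ has a zero $\omega_*$ in the support of $\chi$. By Lemma 3.2(i), this is its only zero in $(0,\pi)$. By Lemma 3.2(ii), the phases $a^{-1}\Psi_k$ converge in $C^\infty$ near the support, up to additive constants. Their nondegenerate critical points tend to $\omega_*$.

The stationary phase formula is uniform for such a family [Hö, Theorem 7.7.5]. It gives
$$\sqrt a\,\Big|\int_0^\pi\chi\,h\,e^{i\Psi_k}\,d\omega\Big|\longrightarrow\chi(\omega_*)\,|h(e^{i\omega_*})|\,\sqrt{\frac{2\pi}{g_L'(\omega_*)}} .$$
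Here $g_L'(\omega_*)=1/(4u_*)$ with $u_*=\tan(\omega_*/2)$. Together with (3.2), this proves (3.3).

Combining the two steps and letting $\eta\to0$ completes the proof. ∎

*Proof of Theorem 3.1.* We may assume that $A$ and $B$ are compact. The mean value property of $hM/Q$ and (2.1) give
$$\frac{\sigma(A)\sigma(B)}{\Pi_n}=\sum_kc_kI_k\le\sqrt{\sigma(A)\sigma(B)}\ \sup_k|I_k| .$$
By Lemmas 2.4 and 3.3,
$$\sqrt{\sigma(A)\sigma(B)}\le\Pi_n\sup_k|I_k|\le\big(2\varrho^{-3/2}+o(1)\big)D_n .$$
Since $\varrho<1$ is arbitrary, the theorem follows. ∎

## 4. Sets avoiding the unit distance

The upper density of $A\subset\mathbb R^n$ is
$$\limsup_{R\to\infty}\frac{\operatorname{vol}(A\cap[-R,R]^n)}{(2R)^n}.$$

**Theorem 4.1.** *We have $m_1(\mathbb R^n)\le Cn^82^{-n}$.*

We begin with some reductions. Given a set avoiding the distance 1, take a compact subset of its intersection with $[-R,R]^n$ and repeat it with period $2R+2$ in each coordinate. For suitable $R$, this loses arbitrarily little density. The resulting periodic set $A$ avoids all distances in some neighborhood of 1. It suffices to bound its density $\delta$.

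Some section of $A$ parallel to a coordinate hyperplane has density at least $\delta$. So we may assume that $n$ is odd and $n\ge3$. Put $q=n-1$.

Let $\varphi(x)$ be the density of $A\cap(A-x)$. This function vanishes near the unit sphere. Its Fourier series has the form
$$\varphi(x)=\sum_\xi c_\xi e^{i\xi\cdot x},\qquad c_\xi\ge0,\quad\sum_\xi c_\xi=\delta,\quad c_0=\delta^2.$$
Introduce the function of one variable
$$\psi(y)=\sum_\xi c_\xi\cos(|\xi|y).$$
It satisfies $|\psi|\le\delta$. The next lemma is the counterpart of Proposition 2.2(iii).

**Lemma 4.2.** *On $[-1,1]$, the function $\psi$ is orthogonal to all polynomials of degree less than $q$.*

*Proof.* In any dimension $d$, for $\operatorname{Re}w>d/2-1$, we have the classical formula
$$\int_{|x|<1}(1-|x|^2)^{w-d/2}e^{i\xi\cdot x}dx=\pi^{d/2}\,\Gamma(w-\tfrac d2+1)\,\Big(\frac2{|\xi|}\Big)^wJ_w(|\xi|),$$
where $J_w$ is the Bessel function. Apply it with $d=1$ and with $d=n$, and sum over $\xi$. For $\operatorname{Re}w>n/2-1$ we get
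$$\int_{-1}^1(1-y^2)^{w-1/2}\psi(y)\,dy=\frac{\pi^{(1-n)/2}\,\Gamma(w+\frac12)}{\Gamma(w-\frac n2+1)}\int_{|x|<1}(1-|x|^2)^{w-n/2}\varphi(x)\,dx .$$

The last integral is an entire function of $w$, because $\varphi$ vanishes near the unit sphere. Hence the identity holds for $\operatorname{Re}w>-1/2$.

The right side vanishes at $w=j+\frac12$ for $j=0,\dots,(n-3)/2$. Thus $\psi$ is orthogonal to the even polynomials of degree at most $n-3$. Being even, it is also orthogonal to all odd polynomials. ∎

For real $t\ne0$, put
$$S(t)=\int_1^\infty\sqrt{(q^2r^{-2}-t^2)_+}\;dr .$$
Then $S(t)=0$ for $|t|\ge q$. For $|t|<q$ we have $S(t)=qv_0-|t|\sinh v_0$, where $v_0>0$ is defined by $\cosh v_0=q/|t|$.

**Lemma 4.3.** *For real $t\neq0$,*
$$\Big|\int_{-1}^1\psi(y)e^{ity}dy\Big|\le Cq\,\delta\,e^{-S(t)}.$$

*Proof.* We may assume that $|t|<q$. The expansion
$$e^{it\cos\theta}=J_0(t)+2\sum_{m\ge1}i^mJ_m(t)\cos m\theta$$
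shows that on $[-1,1]$ the function $e^{ity}$ lies within $2\sum_{m\ge q}|J_m(t)|$ of a polynomial of degree less than $q$.

Shifting the contour in Bessel's integral gives $|J_m(t)|\le e^{|t|\sinh v-mv}$ for every $v>0$. Take $v=v_0+1/q$. Since $|t|\cosh v\le qe^{1/q}$, we have
$$|t|\sinh v-qv\le-S(t)+1.$$
Also $(1-e^{-v})^{-1}\le2q$. Thus the approximation error is at most $Cqe^{-S(t)}$, and Lemma 4.2 gives the claim. ∎

**Lemma 4.4.** *There is an even entire function $G$ of exponential type at most $1/2$, real and square integrable on $\mathbb R$, such that*
$$G(0)\ge\frac{2^{q/2}}{2q},\qquad\int_{\mathbb R}G(t)^2e^{-S(t)}dt\le Cq^5 .$$

*Proof.* Let $f$ solve the initial value problem
$$f''=Vf\ \text{ on }[1,2],\qquad V(r)=\tfrac14(q^2r^{-2}-t^2),\qquad f(1)=0,\quad f'(1)=1 .$$
Set $G(t)=f(2)$. This is an even entire function, real on $\mathbb R$. Apply Gronwall's inequality to the integral equation with kernel $\frac2t\sin\frac{t(r-\rho)}2$. It bounds $|G(t)|$ by $e^{|\operatorname{Im}t|/2}$ times a constant depending on $q$.

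For $t=0$, the solution is
$$f(r)=\frac{r^{\mu_+}-r^{\mu_-}}{\mu_+-\mu_-},\qquad\mu_\pm=\tfrac12\big(1\pm\sqrt{1+q^2}\big).$$
Hence
$$G(0)\ge\frac{2^{(q+1)/2}-1}{q+1}\ge\frac{2^{q/2}}{2q}.$$

For real $t$, consider the energy $E=(f')^2+(1+|V|)f^2$, so that $E(1)=1$. Almost everywhere,
$$E'=2ff'(2V_++1)+|V|'f^2\le\Big(2\sqrt{V_+}+1+\big|(\log(1+|V|))'\big|\Big)E .$$
We have $2\int_1^2\sqrt{V_+}\,dr\le S(t)$. Since $V$ is monotone, the total variation of $\log(1+|V|)$ can be bounded as follows.

- If $|t|\le2q$, the variation is at most $2\log(1+q^2)$. Thus $G(t)^2\le Cq^4e^{S(t)}$.
- If $|t|\ge2q$, then $3t^2/16\le|V|\le t^2/4$ and the variation is at most $\log\frac43$. Thus $G(t)^2\le C/t^2$.

These two estimates give the remaining assertions. ∎

*Proof of Theorem 4.1.* By the Paley–Wiener theorem, the even continuous function
$$K(y)=\frac1{2\pi}\int_{\mathbb R}G(t)^2e^{ity}dt$$
is supported in $[-1,1]$, and its Fourier transform is $G^2$. Since all $c_\xi$ are nonnegative,
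$$\delta^2G(0)^2\le\sum_\xi c_\xi\,G(|\xi|)^2=\int_{-1}^1K(y)\psi(y)\,dy .$$
By Lemmas 4.3 and 4.4,
$$\int_{-1}^1K\psi\,dy=\frac1{2\pi}\int_{\mathbb R}G(t)^2\int_{-1}^1\psi(y)e^{ity}\,dy\,dt\le Cq^6\delta .$$
Using the lower bound for $G(0)$, we conclude that $\delta\le Cq^82^{-q}$. ∎

**Corollary 4.5.** *A partition of $\mathbb R^n$ into measurable sets, each avoiding the distance 1, has at least $c\,2^n/n^8$ parts.*

*Proof.* In a partition into $k$ parts, some part has upper density at least $1/k$. ∎

## 5. Product-free subsets of $SU(N)$

Let $N\ge2$, and let $\mu$ be the normalized Haar measure on $SU(N)$.

**Theorem 5.1.** *There is an absolute constant $\varepsilon>0$ with the following property. If $A_1,A_2,A_3\subset SU(N)$ are measurable and $A_1A_2\cap A_3=\varnothing$, then*
$$\mu(A_1)\mu(A_2)\mu(A_3)\le4^{1-\varepsilon N}.$$
*In particular, a measurable product-free set has measure at most $Ce^{-cN}$.*

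**Remark 5.2.** The set $\{U:\operatorname{Re}U_{11}<-\frac12\}$ is product-free, because a spherical triangle has perimeter at most $2\pi$. Its measure is $e^{-O(N)}$. So the linear dependence of the exponent on $N$ cannot be improved.

Here we do not seek the best constant, and Taylor's formula can replace the Blaschke product.

Irreducible representations $\pi_\lambda$ of $SU(N)$ are indexed by signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)$, taken up to a common shift. Normalize them by $\lambda_{\lfloor N/2\rfloor+1}=0$. The positive and negative parts $\lambda^\pm$ are then Young diagrams with at most $N/2$ rows. Put
$$p(\lambda)=\max(|\lambda^+|,|\lambda^-|),$$
and write $\operatorname{Dim}\lambda$ for the dimension of $\pi_\lambda$.

**Lemma 5.3.** *There is an absolute constant $\varepsilon>0$ such that, for all $\lambda$ and all integers $1\le m\le\varepsilon N$,*
$$\frac{(4\pi p(\lambda))^m}{m!}\le2^{-m}\sqrt{\operatorname{Dim}\lambda}.$$

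*Proof.* We may assume that $p=p(\lambda)\ge1$. By duality, we may also assume that $p=|\lambda^+|$. Weyl's formula
$$\operatorname{Dim}\lambda=\prod_{i<j}\Big(1+\frac{\lambda_i-\lambda_j}{j-i}\Big)$$
shows that $\operatorname{Dim}\lambda\ge\operatorname{Dim}\lambda^+$.

In the hook–content formula for $\operatorname{Dim}\lambda^+$, each numerator is at least $N/2$ and each hook length is at most $p$. Alternatively, we may keep only the factors with $i\le\lfloor N/2\rfloor<j$ in Weyl's formula. These two estimates give
$$\operatorname{Dim}\lambda\ge\Big(\frac N{2p}\Big)^p,\qquad\operatorname{Dim}\lambda\ge\Big(1+\frac pN\Big)^{N/2}.\tag{5.1}$$

Set $x=p/m$. Since $m!\ge(m/e)^m$ and $8\pi e<70$, it suffices to prove that
$$(\operatorname{Dim}\lambda)^{1/(2m)}\ge70x.$$
This is clear for $x\le1/70$.

Suppose that $x\ge5000$ and $N\ge8m$. The second bound in (5.1) gives
$$(\operatorname{Dim}\lambda)^{1/(2m)}\ge\Big(1+\frac{xm}N\Big)^{N/(4m)}\ge\Big(1+\frac x8\Big)^2\ge70x.$$

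In the remaining range, $N/(2p)\ge(10^4\varepsilon)^{-1}$, which exceeds $e^{140}$ for small $\varepsilon$. The first bound in (5.1) then gives $(\operatorname{Dim}\lambda)^{1/(2m)}\ge e^{70x}\ge70x$. ∎

*Proof of Theorem 5.1.* We may assume that the three sets are compact and that $m=\lfloor\varepsilon N\rfloor\ge1$. Put $f_i=1_{A_i}$ and $F=f_1*f_2$. Denote the $\lambda$-isotypic component of a function by a superscript $\lambda$. Schur's orthogonality relations give, as in [Go],
$$\|F^\lambda\|_2\le\frac{\|f_1^\lambda\|_2\,\|f_2^\lambda\|_2}{\sqrt{\operatorname{Dim}\lambda}}.\tag{5.2}$$

Fix $g\in SU(N)$. We can write $g=e^Y$, where $Y$ is skew-Hermitian and traceless, with eigenvalues of modulus at most $2\pi$. Indeed, choose the eigenangles of $g$ in $(-\pi,\pi]$ and let their sum be $2\pi l$. At least $|l|$ of them have the sign of $l$. Shift $|l|$ of those by $2\pi$ in the opposite direction.

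All weights of $\pi_\lambda$ lie in the convex hull of the permutations of $\lambda$. Hence
$$\|d\pi_\lambda(Y)\|\le2\pi\sum_i|\lambda_i|\le4\pi p(\lambda).\tag{5.3}$$

Consider the function
$$\Phi(t)=\int_{A_3}F(xe^{tY})\,\mu(dx)=\sum_\lambda\big\langle F^\lambda(\,\cdot\,e^{tY}),\,f_3^\lambda\big\rangle .$$
By (5.2), (5.3) and Lemma 5.3, this series and its first $m$ termwise derivatives converge uniformly. Moreover,
$$\frac{|\Phi^{(m)}(t)|}{m!}\le2^{-m}\sum_\lambda\|f_1^\lambda\|_2\|f_2^\lambda\|_2\|f_3^\lambda\|_2\le2^{-m}\sqrt{\mu(A_1)\mu(A_2)\mu(A_3)} .$$

The function $F$ is supported in the compact set $A_1A_2$, which is disjoint from the compact set $A_3$. So $\Phi$ vanishes near $t=0$. Taylor's formula gives
$$\int_{A_3}F(xg)\,\mu(dx)=\Phi(1)\le2^{-m}\sqrt{\mu(A_1)\mu(A_2)\mu(A_3)} .$$

This holds for every $g$. The average of the left side over $g$ equals $\mu(A_1)\mu(A_2)\mu(A_3)$. Hence this product is at most $4^{-m}\le4^{1-\varepsilon N}$. ∎

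## 6. Conclusion: what remains of the problem

Theorem 3.1 determines $W_n$ up to an asymptotic factor 2. It does not prove Kalai's conjecture $W_n=D_n$, and we do not know how to remove this factor.

For unit distances, Theorem 4.1 and the construction of [LR] give
$$(3+o(1))^{-n}\le m_1(\mathbb R^n)\le(2-o(1))^{-n}.$$
The true exponential rate remains unknown.

Theorem 5.1 settles Gowers's conjecture, but with a very small constant in the exponent. It is natural to ask whether the set in Remark 5.2 gives the true rate. By analogy with §2, the kernels of [Ol] may be a suitable tool for this question.

## References

[ACMVZ] G. Ambrus, A. Csiszárik, M. Matolcsi, D. Varga, P. Zsámboki, *The density of planar sets avoiding unit distances*, Math. Program. 207 (2024).

[BNOV] C. Bachoc, G. Nebe, F. M. de Oliveira Filho, F. Vallentin, *Lower bounds for measurable chromatic numbers*, Geom. Funct. Anal. 19 (2009).

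[BPT] C. Bachoc, A. Passuello, A. Thiery, *The density of sets avoiding distance 1 in Euclidean space*, Discrete Comput. Geom. 53 (2015).

[CE] H. Cohn, N. Elkies, *New upper bounds on sphere packings I*, Ann. of Math. 157 (2003).

[DOV] E. DeCorte, F. M. de Oliveira Filho, F. Vallentin, *Complete positivity and distance-avoiding sets*, Math. Program. 191 (2022).

[DP] E. DeCorte, O. Pikhurko, *Spherical sets avoiding a prescribed set of angles*, Int. Math. Res. Not. (2016).

[EKLM] D. Ellis, G. Kindler, N. Lifshitz, D. Minzer, *Product mixing in compact Lie groups*, arXiv:2401.15456.

[FW] P. Frankl, R. M. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981).

[Go] W. T. Gowers, *Quasirandom groups*, Combin. Probab. Comput. 17 (2008).

[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

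[Ka] G. Kalai, *Some old and new problems in combinatorial geometry I: around Borsuk's problem*, in: Surveys in Combinatorics 2015, Cambridge Univ. Press.

[Ko] A. Koldobsky, *Fourier Analysis in Convex Geometry*, Amer. Math. Soc., 2005.

[LR] D. G. Larman, C. A. Rogers, *The realization of distances within sets in Euclidean space*, Mathematika 19 (1972).

[MS] P. Mattila, P. Sjölin, *Regularity of distance measures and sets*, Math. Nachr. 204 (1999).

[Mo] A. Montina, *Communication cost of classically simulating a quantum channel with subsequent rank-1 projective measurement*, Phys. Rev. A 84 (2011).

[OV] F. M. de Oliveira Filho, F. Vallentin, *Fourier analysis, linear programming, and densities of distance avoiding sets in $\mathbb R^n$*, J. Eur. Math. Soc. 12 (2010).

[Ol] G. Olshanski, *The problem of harmonic analysis on the infinite-dimensional unitary group*, J. Funct. Anal. 205 (2003).

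[Ra] A. M. Raigorodskii, *On a bound in Borsuk's problem*, Russian Math. Surveys 54 (1999).

[St1] E. M. Stein, *Maximal functions: spherical means*, Proc. Nat. Acad. Sci. USA 73 (1976).

[St2] E. M. Stein, *Harmonic Analysis*, Princeton Univ. Press, 1993.

[Wi] H. S. Witsenhausen, *Spherical sets without orthogonal point pairs*, Amer. Math. Monthly 81 (1974).
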